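\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\sE}{\mathsf E}
\newcommand{\bs}{\bar\sigma}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\Gl}{\Gamma^{\mathrm{lin}}}
\newcommand{\Err}{\mathrm{Err}}
\title{Sharp KPZ Fluctuations via Weighted Entropy\\ for Non-Stationary, Non-Attractive Particle Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

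\begin{document}

\begin{abstract}
We study exclusion processes on $\Z$ with general finite-range interactions that preserve the Bernoulli measures. The asymmetry is fixed and the flux is convex or concave. These models are typically neither integrable nor attractive. For flat, step and other non-focusing deterministic initial data, we prove that the height has variance of exact order $t^{2/3}$, and that its tails on the scale $t^{1/3}$ are bounded by $\exp(-cs^{3/2})$. We also show that a window of $t^{2/3}$ sites is close to having bounded relative entropy with respect to equilibrium, so the height is tight under KPZ scaling and its limit points are locally Brownian. For rough data with densities away from $0$ and $1$, including through shocks, the height stays within $t^{1/3}(\log t)^{2/3}$ of the Hopf--Lax solution. The proof rests on a comparison principle that holds down to the KPZ scale and uses no monotone coupling.
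\end{abstract}
\maketitle

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) theory \cite{KPZ} concerns one-dimensional interfaces whose speed depends nonlinearly on their slope. It predicts fluctuations of size $t^{1/3}$ at time $t$, correlated over distances $t^{2/3}$. The prediction should not depend on the microscopic rules, nor on starting in equilibrium.

Under weak asymmetry, Yang \cite{Y} derived the KPZ equation from non-stationary zero-range processes. His argument has two ingredients. One is approximation by measures of bounded relative entropy, to which the energy solutions of \cite{GJ} apply. The other is a comparison principle for heights, which comes from attractiveness. We prove analogues of both ingredients at fixed asymmetry and without attractiveness, and we deduce the KPZ exponent. At fixed asymmetry the available methods are the following.
\begin{itemize}
\item Exact formulas give the limit laws for integrable models \cite{J,MQR,ACH}. Quastel and Sarkar \cite{QS} compared finite-range exclusion with constant rates to TASEP. See \cite{DZ} for the perturbative regime and random initial data in which this applies.
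\item Monotone couplings give the exponent for certain stationary attractive systems \cite{BS,BKS,LNS}. They also give the hydrodynamic limit for all times \cite{R,BGRS}.
\item Without attractiveness much less is known. For stationary lattice gases with Bernoulli measures, Quastel and Valk\'o \cite{QV} placed the diffusivity between $t^{1/4}$ and $t^{1/2}$ in a Laplace transform sense, where $t^{1/3}$ is predicted. Out of equilibrium, the relative entropy method \cite{Yau} is a law of large numbers for smooth solutions. Compensated compactness \cite{FT} passes shocks, but needs a diverging microscopic viscosity.
\end{itemize}

\begin{definition}\label{def:model}
Fix $r\ge2$ and rates $c(\alpha,\alpha')\ge0$, indexed by distinct patterns $\alpha,\alpha'\in\{0,1\}^r$ with the same number of particles. The process $\eta_t\in\{0,1\}^{\Z}$ evolves as follows: for each $y$, the pattern $\alpha$ in the window $\{y+1,\dots,y+r\}$ becomes $\alpha'$ at rate $c(\alpha,\alpha')$. Let $\nu_p$ be the Bernoulli product measure of density $p$. The \emph{flux} is
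\[
f(p)=\nu_p(j),\qquad j(\alpha)=\sum_{\alpha'}c(\alpha,\alpha')\sum_i i(\alpha'_i-\alpha_i).
\]
We make three assumptions.
\begin{itemize}
\item The measures $\nu_p$ are invariant. That is, for some function $\psi$ of $r-1$ sites,
\begin{equation}\label{eq:div}
\sum_{\alpha'}\big(c(\alpha',\alpha)-c(\alpha,\alpha')\big)=\psi(\alpha_2,\dots,\alpha_r)-\psi(\alpha_1,\dots,\alpha_{r-1}).
\end{equation}
\item We have $c(\alpha,\alpha')+c(\alpha',\alpha)>0$ whenever $\alpha,\alpha'$ differ by an exchange of two adjacent sites.
\item We have $f''>0$ on $(0,1)$.
\end{itemize}
\end{definition}

The case $f''<0$ reduces to this one by exchanging particles and holes. Condition \eqref{eq:div} is the divergence condition of \cite{QV}. The second assumption can be arranged whenever the nearest-neighbour jumps in one direction all have positive rate, by sharing a small part of that rate among the bonds of the window.

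\subsection{Height Function and Classical Solutions}
The height satisfies $h(t,x)-h(t,x-1)=\eta_{t,x}$. It drops by one at $x$ when a particle crosses from $x$ to $x+1$, and rises by one at a crossing in the other direction. We compare it with solutions of
\begin{equation}\label{eq:HJ}
\partial_\tau\zeta+f(\partial_y\zeta)=0.
\end{equation}

\begin{definition}\label{def:reg}
Fix $\delta\in(0,1/2)$ and $A\ge1$. A function $\zeta$ is \emph{$T$-smooth} if
\[
\partial_y\zeta\in[\delta,1-\delta],\qquad|\partial_y^2\zeta|\le AT^{-1},\qquad|\partial_y^3\zeta|\le AT^{-3/2}.
\]
Given a deterministic initial height, the point $(t,x)$ is \emph{regular} if there is a $t$-smooth solution $\zeta$ of \eqref{eq:HJ} on $[0,t]\times\R$ such that
\[
h(0,\cdot)\ge\zeta(0,\cdot)-At^{1/3}\ \text{ on }\Z,\qquad h(0,y_0)\le\zeta(0,y_0)+At^{1/3}.
\]
Here $y_0$ is an integer nearest to the foot of the characteristic of $\zeta$ through $(t,x)$.
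\end{definition}

For \emph{flat} data, meaning that $h(0,y)-ay$ is bounded with $0<a<1$, every point is regular with $\zeta=ay-f(a)\tau$. For \emph{step} data $h(0,y)=\max(y,0)$, the same $\zeta$ shows that $(t,x)$ is regular when $x/t=f'(a)$ and $a\in[\delta,1-\delta]$.

\subsection{Main Results}
All constants depend only on the rates, on $\delta$ and $A$, and on the parameters named in each statement.

\begin{theorem}\label{thm:main}
If $(t,x)$ is regular and $t\ge1$, then
\[
\PP\big(|h(t,x)-\zeta(t,x)|\ge st^{1/3}\big)\le Ce^{-cs^{3/2}}\qquad\text{for }0<s\le t^{2/3}.
\]
Moreover, for $t\ge t_0$,
\[
ct^{2/3}\le\operatorname{Var}h(t,x)\le Ct^{2/3}.
\]
\end{theorem}

The next result says that the bounded-entropy property, which is imposed on the approximating data in \cite{Y}, is produced by the dynamics on the KPZ scale.

\begin{theorem}\label{thm:ent}
Fix $R\ge1$ and $\varepsilon>0$. Let $(t,x)$ be regular with $t\ge t_0$, and put $a=\partial_y\zeta(t,x)$. The law of $(\eta_{t,y}:|y-x|\le Rt^{2/3})$ is within total variation distance $\varepsilon$ of a measure whose relative entropy with respect to $\nu_a$ is at most $C$.
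\end{theorem}

By \eqref{eq:ei} and Donsker's theorem, the interpolated profiles
\[
z\mapsto t^{-1/3}\big(h(t,x+zt^{2/3})-\zeta(t,x)-azt^{2/3}\big)
\]
are therefore tight in $C(\R)$. The increments of every limit point are locally absolutely continuous with respect to a Brownian motion.

We now allow arbitrary data and arbitrary points. Let $V>\max|f'|$ be the constant of Lemma \ref{lem:graph}, and set
\[
\mathfrak h^\delta(t,x)=\min_{y\in\Z,\ |y-x|\le Vt}\Big\{h(0,y)+\max_{\delta\le q\le1-\delta}\big[q(x-y)-tf(q)\big]\Big\}.
\]
Then $\mathfrak h=\mathfrak h^0$ is the Hopf--Lax solution of \eqref{eq:HJ}, and $0\le\mathfrak h-\mathfrak h^\delta\le2V\delta t$.

\begin{theorem}\label{thm:all}
For every initial height, all $t\ge1$, $x\in\Z$ and $0<s\le t^{2/3}$,
\[
\PP\Big(|h(t,x)-\mathfrak h(t,x)|\ge6(\mathfrak h-\mathfrak h^\delta)(t,x)+st^{1/3}\Big)\le Ct\,e^{-cs^{3/2}}.
\]
\end{theorem}

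Suppose $h(0,\cdot)$ is within $O(t^{1/3})$ of a function with slopes in $[\delta,1-\delta]$. Then $\mathfrak h-\mathfrak h^\delta=O(t^{1/3})$, and the total error is $O(t^{1/3}(\log t)^{2/3})$ with high probability, whatever shocks have formed. By Theorem \ref{thm:main}, the exponent $1/3$ is optimal for every model in the class.

\subsection{Additional Background and Comments}
The splitting of relative entropy into conditional entropies is that of the Lu--Yau martingale method \cite{LY}. Weighted relative entropies are used for deterministic shocks in \cite{KV}. Testing a single entropy inequality against a function of the height is the idea by which De Lellis, Otto and Westdickenberg \cite{DOW} identify viscosity solutions of the Burgers equation, and the function $B$ in \eqref{eq:B} is the analogue of their div--curl quantity. Our comparison argument is modelled on \cite{CL}. The new ingredient is Proposition \ref{prop:local}, which keeps the thermal corrections to $B$ exactly and shows that they have a sign.

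We do not identify the limit law, and we do not remove the logarithm at non-regular points. The computation uses the Bernoulli measures, so the zero-range processes of \cite{Y} are not covered.

\subsection{Speed-Change Exclusion Processes}
Let a particle at $x$ jump to an empty site $x+1$ at rate $1+\gamma(\eta_{x-1}+\eta_{x+2})$. This is a gradient model of the kind studied in \cite{GJ}, with flux $p(1-p)(1+2\gamma p)$. Our results apply for $-1/4\le\gamma\le1/2$. The model is attractive only when $\gamma=0$, which is TASEP.

\subsection{Notation}
We write $\pi(F)$ for the expectation of $F$ under $\pi$, and $\chi(a)=a(1-a)$. The relative entropy of Bernoulli$(p)$ with respect to Bernoulli$(a)$ is $S(p|a)$. For $a$ in a compact subset of $(0,1)$, it is comparable to $(p-a)^2$.

For a function $F$ of $r-1$ sites, $F$ and $\bar F$ denote its values on the first and on the last $r-1$ sites of a window. Put $L_0F(\alpha)=\sum_{\alpha'}c(\alpha,\alpha')(F(\alpha')-F(\alpha))$. By \eqref{eq:div},
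\begin{equation}\label{eq:exch}
\pi(L_0F)=\pi\big((\bar\psi-\psi)F\big)\qquad\text{for every exchangeable }\pi.
\end{equation}
Taking $F=\sum_ii(\alpha_i-p)$ gives
\begin{equation}\label{eq:psi}
\chi(p)\,\partial_p\nu_p(\psi)=f(p).
\end{equation}

\section{Weighted Entropy Estimates}

The estimate of this section rests on three observations.
\begin{itemize}
\item Reveal the sites from left to right, and weight the conditional entropy of each site by $e^{-\theta(h-\zeta)}$. A move lying entirely to the left of a site does not change its weight. By convexity, such a move can only decrease that site's term.
\item What remains of the time derivative is a function of the conditional law of $r$ consecutive sites. This is a point in a fixed finite-dimensional simplex, so no block averages are needed.
\item Near equilibrium, and up to telescoping terms, this function is a negative multiple of $\theta(\kappa^2+\kappa v^2+v^4/3)$. Here $v$ is a conditional mean and $\kappa$ a conditional covariance. The errors have size $\theta^5$, and this produces the scaling $\theta^3t\approx1$.
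\end{itemize}

\subsection{The Rigorous Construction}
In this section only the windows inside $(-L,L]$ are active, and the initial height is deterministic. Thus $h(\tau,x)$ is measurable with respect to $\cF_x=\sigma(\eta_y:-L<y\le x)$.

Fix a small $\theta>0$, a function $\zeta(\tau,y)$ with slopes in a compact interval $J\subset(0,1)$, and a smooth function $\beta$ on $J$. Set
\[
a_x=\zeta(\tau,x)-\zeta(\tau,x-1),\qquad w_x=\tfrac12e^{-\theta(h(\tau,x-1)-\zeta(\tau,x-1))}.
\]
Given laws $\mu_\tau$, let $p_x=\mu_\tau(\eta_x=1\,|\,\cF_{x-1})$, and let $\pi_y$ be the law of $(\eta_{y+1},\dots,\eta_{y+r})$ given $\cF_y$. Define
\[
z=\sum_x\mu_\tau(w_x),\qquad e=\sum_x\mu_\tau\big(w_xS(p_x|a_x)\big),\qquad\cJ=\sum_x\mu_\tau\big(w_x\beta(a_x)\big)-e.
\]

\begin{definition}
Fix $(\tau,y)$ and a law $\pi$ on $\{0,1\}^r$. Write $a=a_{y+1}$, $p=\pi(\alpha_1=1)$ and $v=p-a$. Put
\[
\omega_i=e^{-\theta\sum_{k<i}(\alpha_k-a_{y+k})},\qquad s_i=\log\frac{\pi(\alpha_i|\alpha_1,\dots,\alpha_{i-1})}{\nu_{a_{y+i}}(\alpha_i)},\qquad G_\pi=\sum_{i\le r}\omega_i\big(s_i-\beta(a_{y+i})\big),
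\]
and
\begin{align*}
\Gamma_y(\pi)={}&2\sum_{\alpha,\alpha'}\pi(\alpha)c(\alpha,\alpha')\Big(e^{(G_\pi(\alpha')-G_\pi(\alpha))/2}-1\Big)\\
&+\theta\,\partial_\tau\zeta(\tau,y)\big(S(p|a)-\beta(a)\big)-\partial_\tau a\,\big(v/\chi(a)+\beta'(a)\big).
\end{align*}
Let $\pi^k$ be the law of the last $r-1$ sites given $\alpha_1=k$. For a bounded function $g$ of laws on $r-1$ sites, set
\[
\cK g(\pi)=\sum_{k=0,1}\pi(\alpha_1=k)\,e^{-\theta(k-a)}g(\pi^k).
\]
By $g(\pi)$ we mean $g$ evaluated at the law of the first $r-1$ sites.
\end{definition}

Up to a smooth factor, $\pi(\alpha)e^{(G_\pi(\alpha')-G_\pi(\alpha))/2}$ is a product of the conditional probabilities along $\alpha$ and $\alpha'$, raised to powers close to $1/2$. Hence $\Gamma_y$ and its derivatives in the parameters extend continuously to the closed simplex. Also, for any functions $g_y$, the sum over $y$ of
\begin{equation}\label{eq:tel}
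\mu_\tau\big(w_{y+1}(\cK g_{y+1}-g_y)(\pi_y)\big)=\mu_\tau\big(w_{y+2}\,g_{y+1}(\pi_{y+1})\big)-\mu_\tau\big(w_{y+1}\,g_y(\pi_y)\big)
\end{equation}
telescopes.

\begin{lemma}\label{lem:evol}
Let $E$ be an event with $\PP(E)\ge e^{-H}$, on which $w_x\le1/2$ for all $x$ and all $\tau\in[\tau_1,\tau_2]$. Let $w_\partial$ bound the weights within $r$ sites of $\pm L$ on $E$. If $\mu_\tau$ is the law of $\eta_\tau$ given $E$, then
\[
\cJ(\tau_1)-\cJ(\tau_2)\le H+\int_{\tau_1}^{\tau_2}\sum_y\mu_\tau\big(w_{y+1}\Gamma_y(\pi_y)\big)\,d\tau+C(\tau_2-\tau_1)w_\partial.
\]
\end{lemma}

\begin{proof}
The map $\tau\mapsto\mu_\tau$ is Lipschitz. Suppose first that $\mu_\tau$ has full support. Write $P_x(\eta)=\mu_\tau(\eta_x|\eta_{<x})$ and
\[
G_\tau(\eta)=\sum_xw_x\Big(\log\frac{P_x(\eta)}{\nu_{a_x}(\eta_x)}-\beta(a_x)\Big),
\]
so that $\mu_\tau(G_\tau)=-\cJ(\tau)$. Let $\mathcal L$ be the generator. The variable
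\[
M=\exp\Big(G_{\tau_2}(\eta_{\tau_2})-G_{\tau_1}(\eta_{\tau_1})-\int_{\tau_1}^{\tau_2}e^{-G}(\partial_\tau+\mathcal L)e^{G}\,d\tau\Big)
\]
has mean one. By Jensen's inequality, $\mathbf E[\log M\,|\,E]\le H$.

The conditional mean of $\partial_\tau\log P_x$ given $\cF_{x-1}$ is zero. So $\mu_\tau(\partial_\tau G)$ gives the second line of $\Gamma_y$, together with boundary terms.

Now consider a move $\eta\to\eta'$ in the window at $y$. It does not affect the terms with $x\le y$. The terms with $x>y+r$ contribute the factor $\prod_{x>y+r}(P_x(\eta')/P_x(\eta))^{w_x}$. Since $w_x\le1$ is $\cF_{x-1}$-measurable, successive conditioning and Jensen's inequality bound the mean of this factor given $\cF_{y+r}$ by $1$. The remaining terms contribute $\exp(w_{y+1}(G_{\pi_y}(\alpha')-G_{\pi_y}(\alpha)))$. Finally, $e^{wb}-1\le2w(e^{b/2}-1)$ for $0\le w\le1/2$. This gives the first line of $\Gamma_y$.

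In general, build $G$ from $\mu^\varepsilon=(1-\varepsilon)\mu+\varepsilon\nu_{1/2}$ and let $\varepsilon\to0$. Each $P_x$ converges, to $1/2$ if the conditioning event is $\mu$-null. On the support of $\mu$ we have $e^{G(\eta')-G(\eta)}\le C_L/\mu^\varepsilon(\eta)$, so dominated convergence applies to the generator term. For every marginal, $\mu\,\partial_\tau\log\mu^\varepsilon$ converges boundedly to $\partial_\tau\mu$, because $\partial_\tau\mu=0$ for almost every $\tau$ at which $\mu=0$. So the terms containing $\partial_\tau\log P_x$ vanish in the limit.
\end{proof}

\subsection{The Local Inequality}

\begin{proposition}\label{prop:local}
Fix $J$ and $\sigma_1\ge1$. There are $c,\theta_0,\Lambda_0>0$ with the following property. For each $0<|\bs|\le\sigma_1$ there is a smooth function $\beta_0$ on $J$, with $c\le\beta_0\le1/c$ and $|\beta_0'|\le1/c$, for which the following holds.

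Let $\beta=b\bs\beta_0$ with $b\in\{1.8,\,2.5\}$, and let $\theta\le\theta_0$. Suppose that
\begin{equation}\label{eq:HJs}
\partial_\tau\zeta+f(\partial_y\zeta)=\sigma(\tau),\qquad\sigma(\tau)/\bs\in[1,1.2],
\end{equation}
and that
\[
\Lambda_0\theta^2\le|\bs|,\qquad\Lambda_0|\partial_y^2\zeta|\le\theta|\bs|,\qquad\Lambda_0|\partial_y^3\zeta|\le\theta|\bs|^{3/2}.
\]
Then there are uniformly bounded functions $g_y$ such that, for all $\pi$,
\[
\Phi(\pi):=\Gamma_y(\pi)-(\cK g_{y+1}-g_y)(\pi)\le-c\,\theta\,(\bs^2+v^4).
\]
\end{proposition}

\begin{proof}
In Steps 1--4 we treat the \emph{frozen} case, in which $a_{y+i}=a$ for all $i$, $\partial_\tau a=0$ and $\partial_\tau\zeta=\sigma-f(a)$. We write $\chi=\chi(a)$ and $n=r-1$, and
\[
\xi_i=\alpha_i-a,\qquad X=\sum_{i\le n}\xi_i,\qquad X_2=\sum_{i<k\le n}\xi_i\xi_k,\qquad W=\sum_{i\le r}\omega_i.
\]
Normalise $\psi$ so that $\nu_a(\psi)=0$. Put
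\[
\lambda=\log\frac{p(1-a)}{a(1-p)},\qquad\Psi(\lambda)=\nu_p(\psi),\qquad P=\log\nu_a(e^{\lambda\xi_1}).
\]
By \eqref{eq:psi}, $\Psi'(\lambda)=f(p)$. Since $\xi_i$ takes only two values,
\[
e^{-\theta\xi_i}=1+k_\theta-\hat\theta\xi_i,\qquad k_\theta=\tfrac12\chi\theta^2+O(\theta^3),\qquad\hat\theta=\theta+(a-\tfrac12)\theta^2+O(\theta^3).
\]
Note also that $L_0W=\theta j+O(\theta^2)$.

We measure the distance from $\pi$ to a product measure as follows. Let $m_k=\pi(\xi_1\cdots\xi_k)$, $\kappa=m_2-v^2$ and $\epsilon=\|\pi-\nu_p\|$, and define
\[
\cD=\sum_{\alpha,\alpha'}c(\alpha,\alpha')\big(\sqrt{\pi(\alpha)}-\sqrt{\pi(\alpha')}\big)^2,\qquad\cV=\kappa^4+\sum_{k=2}^{n}(m_{k+1}-vm_k)^2.
\]
By the second assumption of Definition \ref{definition-dummy}, $\pi$ is within $C\sqrt\cD$ of an exchangeable law. For $k\ge3$ we have $m_k-v^k=O(\sqrt\cV+|v\kappa|)$. Comparing moments gives
\begin{equation}\label{eq:decomp}
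\pi=\nu_p+\kappa\chi^{-2}\Big(\sum_{i<k\le r}\xi_i\xi_k\Big)\nu_a+O\big(\sqrt{\cD+\cV}+|v\kappa|\big).
\end{equation}
In particular, $\cD=\cV=0$ only if $\pi=\nu_p$.

The \emph{near region} is $\{|v|+\epsilon\le\delta_0\}$, with $\delta_0$ to be chosen. There we put $N=v^2+\epsilon+|\bs|$, and we write $\Err$ for any quantity with
\[
|\Err|\le C\big(\delta_0+\Lambda_0^{-1/2}+\theta\big)N^2+CN\sqrt{\cD+\cV}.
\]

\emph{Step 1: first variation.} Let $\psi^p_i=\nu_p(\psi|\alpha_1,\dots,\alpha_i)$ and $Y^p=\sum_{i\le n}\omega_i(\psi_i^p-\psi_{i-1}^p)$. Define $\gamma(p)$ by $\gamma(a)=0$ and
\[
\frac{d\gamma}{d\lambda}=\nu_p(Y^pX)=\nu_p\Big(\psi\sum_{i\le n}\omega_i(\alpha_i-p)\Big).
\]
Set $g(\pi)=\gamma(p)+\pi(Y^p)$, which is a polynomial in $\pi$. The choice of $\gamma$ makes the derivative of $g$ at $\nu_p$, in a direction $F\nu_p$ with $\nu_p(F)=0$, equal to $\nu_p(FY^p)$. At $\theta=0$ we have $g(\pi)=\pi(\psi)$. With $G^0_\pi=\sum_i\omega_is_i$, consider
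\[
\Gl(\pi)=\pi(L_0G^0_\pi)-\theta f(a)S(p|a)-(\cK-1)g(\pi).
\]

We differentiate $\Gl$ at $\nu_p$ in the direction $F\nu_p$. The variation of $s_i$ is $F_i-F_{i-1}$, where $F_i=\nu_p(F|\alpha_1,\dots,\alpha_i)$. By \eqref{eq:exch}, the variation of $G^0_\pi$ contributes
\[
\nu_p\Big((\bar\psi-\psi)\sum_i\omega_i(F_i-F_{i-1})\Big)=\nu_p\big(F(e^{-\theta\xi_1}\bar Y^p-Y^p)\big).
\]
The variation of $(\cK-1)g$ is this same quantity plus $\gamma\,\nu_p(Fe^{-\theta\xi_1})$.

Next, $G^0_{\nu_p}=\sum_i\omega_i(\lambda\xi_i-P)$. The sum $\sum_i\omega_i(e^{-\theta\xi_i}-1)$ telescopes to a function of the number of particles, so $L_0$ annihilates it. Therefore
\begin{equation}\label{eq:LG}
G^0_{\nu_p}=(\lambda k_\theta/\hat\theta-P)\,W+\text{a function of the number of particles}.
\end{equation}
The derivative of $\Gl$ is thus $\nu_p(FU)$, where
\begin{align}
U&=(\lambda k_\theta/\hat\theta-P)L_0W+\big(\hat\theta\gamma-\theta\lambda f(a)\big)\xi_1\notag\\
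&=\theta\big[-Pj+(\Psi-\lambda f(a))\xi_1\big]+O(\theta^2|\lambda|),\label{eq:U}
\end{align}
locally uniformly in $p\in(0,1)$. Near $p=a$ this reads
\begin{equation}\label{eq:U2}
U=\frac{\theta v^2}{2\chi}\big(f'(a)\xi_1-j\big)+O(\theta|v|^3+\theta^2|v|).
\end{equation}

Since $\Gl(\nu_a)=0$, we may integrate \eqref{eq:U} along $p\mapsto\nu_p$. This gives $\Gl(\nu_p)=\theta B(p)+O(\theta^2)$, where $\bar f(q)=f(q)-f(a)-f'(a)(q-a)$ and
\begin{equation}\label{eq:B}
B(p)=\int_a^p\frac{(p-a)\bar f(q)-(q-a)\bar f(p)}{\chi(q)}\,dq=-\frac{f''(a)}{12\chi}v^4+O(|v|^5).
\end{equation}
By convexity, $B(p)<0$ for every $p\in[0,1]\setminus\{a\}$.

We need one further cancellation. We have $\gamma=\Psi-\theta\lambda\,\nu_a(\psi X_2)+O(\theta\lambda^2+\theta^2|\lambda|)$. So the coefficient of $\theta^2\lambda$ in $\partial_p\Gl(\nu_p)$ is
\[
\tfrac12\chi f'(a)+(a-\tfrac12)f(a)-\nu_a(\psi X_2).
\]
This vanishes, because $\nu_a(\psi X_2)=\frac12\chi^2\partial_p^2\nu_p(\psi)|_{p=a}=\frac12\chi^2(f/\chi)'(a)$. Hence, in the near region,
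\begin{equation}\label{eq:pure}
\Gl(\nu_p)=\theta B(p)+O(\theta^2|v|^3+\theta^3v^2).
\end{equation}

\emph{Step 2: second variation.} Let $\pi=(1+\varsigma\sum_{i<k\le r}\xi_i\xi_k)\nu_a$ with $\varsigma=\kappa/\chi^2$ small. This law is exchangeable, and it has $p=a$ and $s_1=0$. Also, $\pi^k=(1+\varsigma((k-a)X+X_2))\nu_a$.

For laws $\pi'$ on $n$ sites, let $g_*(\pi')=\pi'(\psi\sum_{i\le n}\omega_is_i)$. Then
\[
\pi(\bar\psi G^0_\pi)=\cK g_*(\pi),\qquad\pi(\psi G^0_\pi)=g_*(\pi)+\pi(\psi\omega_rs_r).
\]
The mean of $s_r$ given the first $n$ sites is $\frac12\varsigma^2\chi X^2+O(\varsigma^3)$. So \eqref{eq:exch} gives
\begin{equation}\label{eq:sec}
\Gl(\pi)=(\cK-1)(g_*-g)(\pi)-\tfrac12\varsigma^2\chi\,\nu_a(\psi e^{-\theta X}X^2)+O(\varsigma^3).
\end{equation}

The function $g_*-g$ vanishes at $\nu_a$, and so does its derivative. Thus $(g_*-g)((1+F)\nu_a)=Q(F,F)+O(\|F\|^3)$ for a symmetric bilinear form $Q$. At $\theta=0$ we have $Q(F,F')=\frac12\nu_a(\psi FF')$. By the definition of $\gamma$, the $\lambda$-derivative of $(g_*-g)(\nu_p)$ is the $\nu_p$-covariance of $\psi\sum_{i\le n}\omega_i(\lambda\xi_i-P)$ with $X$. Therefore
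\[
Q(X,X)=\tfrac12\nu_a\Big(\psi X\sum_{i\le n}\omega_i\xi_i\Big)=\tfrac12\nu_a(\psi X^2)-\tfrac12\theta\,\nu_a(\psi XX_2)+O(\theta^2).
\]
Up to $O(\varsigma^3)$, the first term on the right of \eqref{eq:sec} equals
\[
\varsigma^2\big[\nu_a(e^{-\theta\xi_1}\xi_1^2)\,Q(X,X)+2\nu_a(e^{-\theta\xi_1}\xi_1)\,Q(X,X_2)+k_\theta Q(X_2,X_2)\big].
\]
Now use $\nu_a(\xi_1^3)=\chi(1-2a)$ and $2X_2=X^2-n\chi-(1-2a)X$. The coefficient of $\theta\varsigma^2$ in \eqref{eq:sec} is
\begin{align*}
\tfrac12\chi\,\nu_a\big(\psi[X^3-3XX_2-(1-2a)X^2]\big)&=-\tfrac14\chi\,\nu_a\big(\psi[X^3-3n\chi X-(1-2a)X^2]\big)\\
&=-\tfrac14\chi\big(\Psi'''(0)-(1-2a)\Psi''(0)\big)=-\tfrac14\chi^3f''(a).
\end{align*}

We now expand the smooth function $\theta^{-1}(\Gl-\Gl|_{\theta=0})$ around $\nu_p$ to second order. Its value is given by \eqref{eq:pure} and its gradient by \eqref{eq:U2}. We have just computed its Hessian in the direction singled out by \eqref{eq:decomp}, up to $O(|v|+\theta)$. In that direction $j$ has mean $f''(a)/2$ and $\xi_1$ has mean $0$. Since $\theta^2\le N/\Lambda_0$, we obtain in the near region
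\begin{equation}\label{eq:quartic}
\Gl-\Gl|_{\theta=0}=-\theta\,\frac{f''(a)}{4\chi}\Big(\kappa^2+\kappa v^2+\frac{v^4}3\Big)+\theta\,\Err.
\end{equation}

\emph{Step 3: the remaining frozen terms.} Let $\Phi_0=\Gamma_y-(\cK-1)(g+\beta f'(a))$. At $\theta=0$, \eqref{eq:div} gives $\Phi_0=-\cD$. With $\mathsf q(b)=2(e^{b/2}-1)-b$, we have exactly
\begin{align*}
\Phi_0={}&\Gl+\sum_{\alpha,\alpha'}\pi(\alpha)c(\alpha,\alpha')\,\mathsf q\big(G_\pi(\alpha')-G_\pi(\alpha)\big)+\theta\sigma S(p|a)\\
&-\beta\big[\pi(L_0W)+\theta(\sigma-f(a))+f'(a)(k_\theta-\hat\theta v)\big].
\end{align*}
In the near region, the argument of $\mathsf q$ is $O(\sqrt\cD)$ at $\theta=0$. By \eqref{eq:LG} it differs from that value by $O(\theta N)$. So the sum differs from its value at $\theta=0$ by $\theta\,\Err$.

Write $W=W'+e^{-\theta X}=1+e^{-\theta\xi_1}\bar W'$, where $W'=\sum_{i\le n}\omega_i$. By \eqref{eq:exch},
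\[
\nu_a(L_0W)=k_\theta\nu_a(\psi W')-(1+k_\theta)^n\Psi(-\theta)=\theta f(a)-\tfrac12\theta^2\chi f'(a)+O(\theta^3).
\]
The square bracket is therefore
\[
\theta\big(\sigma+\pi(j)-f(a)-f'(a)v\big)+O\big(\theta^2(|v|+\epsilon+\theta)\big).
\]
By \eqref{eq:decomp}, its product with $\beta$ is $\theta\beta(\sigma+\frac12f''(a)m_2)+\theta\,\Err$.

Put $\tilde\sigma=2\sigma/f''(a)$, $\tilde\beta=2\chi\beta$ and $\tilde m=m_2+\tilde\sigma$. Note that $\kappa^2+\kappa v^2+v^4/3=m_2^2-m_2v^2+v^4/3$. Combining the above with \eqref{eq:quartic} gives
\[
\Phi_0=-\cD-\theta\,\frac{f''(a)}{4\chi}\Big(\tilde\sigma^2+(\tilde\beta-2\tilde\sigma)\tilde m+\tilde m^2-\tilde mv^2+\frac{v^4}3\Big)+\theta\,\Err.
\]

For $|\bs|\le\sigma_0$, with $\sigma_0$ fixed in Step 6, we choose $\beta_0=1/(\chi f'')$. Then $\tilde\beta/\tilde\sigma\in[1.5,2.5]$. The large parenthesis is then at least $\frac12\tilde\sigma^2+\frac78\tilde m^2-\tilde mv^2+\frac13v^4$, which is positive definite in $(\tilde\sigma,\tilde m,v^2)$. Hence, in the near region,
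\begin{equation}\label{eq:near}
\Phi_0\le-\cD-c\,\theta(\bs^2+\kappa^2+v^4)+\theta\,\Err.
\end{equation}

On the whole simplex, and for any bounded $\beta$, we have $\Phi_0=-\cD+\theta\Phi_1+O(\theta^2)$ with $\Phi_1$ continuous. The same formulas give
\begin{equation}\label{eq:far}
\Phi_1(\nu_p)=B(p)+\sigma S(p|a)-\beta\big(\sigma+\bar f(p)\big)
\end{equation}
for $0<p<1$, and by continuity for $0\le p\le1$.

\emph{Step 4: a penalty for non-product laws.} Let $\Theta=v^4+\sum_{k=2}^nm_k^2$. For $1\le k\le n$, view $m_k(\pi^{\alpha_1})$ as a random variable under $\pi$. It has mean $m_k+O(\sqrt\cD)$. Its covariance with $\xi_1$ is $m_{k+1}-vm_k+O(\sqrt\cD)$, so its variance is at least the square of this quantity. For $k=1$ we also use that a variable with mean $\bar v$ and variance $d$ has fourth moment at least $\bar v^4+d^2$. It follows that
\begin{equation}\label{eq:pen}
(\cK-1)\Theta\ge c\cV-C\cD-CN\sqrt\cD-C\theta N^2
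\end{equation}
in the near region. The same bound holds on the whole simplex with $N$ replaced by $1$.

\emph{Step 5: variable slope.} Let $\nu^y=\bigotimes_i\nu_{a_{y+i}}$. With $M$ to be chosen so that $\theta M\le1$, define
\[
g_y=g-g(\nu^y)+\beta(a)f'(a)+\theta M\Theta,\qquad\text{all taken at }a=a_{y+1}.
\]
In the frozen case, $\Phi=\Phi_0-\theta M(\cK-1)\Theta$. We now bound the difference $\Xi$ between $\Phi$ and its frozen version.

Let $\varrho_2=\theta|\bs|/\Lambda_0$, $\varrho_3=\theta|\bs|^{3/2}/\Lambda_0$ and $a'=\partial_y^2\zeta(\tau,y)$. Then
\begin{gather*}
a_{y+i}=a+(i-1)a'+O(\varrho_3),\qquad\partial_\tau a=-f'(a)a'+O(\varrho_2^2+\varrho_3),\\
\partial_\tau\zeta=\sigma-f(a)+O(\varrho_2).
\end{gather*}
Hence $|\Xi|\le C\theta/\Lambda_0$ on the whole simplex.

In the near region, the terms of $\Xi$ involving $\beta$, $\sigma$ or $M$ are $O(\varrho_2N)$. So is the term arising from the error in $\partial_\tau\zeta$. We therefore discard them. What remains has the form
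\[
\Xi(\pi)=a'\,\Xi'(\pi)+O(\varrho_2^2+\varrho_3),
\]
where $\Xi'$ is smooth and the error bound holds in $C^1$.

With those terms discarded, $\Phi(\nu^y)=0$ exactly. The frozen version is $O(\varrho_2^2)$ at $\nu^y$, since it vanishes to first order at $\nu_a$ by Step 1. So $\Xi(\nu^y)=O(\varrho_2^2)$.

At $\theta=0$ and $\pi=\nu_p$, the two lines of $\Gamma_y$ contribute $-f(p)/\chi$ and $f'(a)v/\chi$ to $\Xi'$. By \eqref{eq:psi}, the term $g(\nu^y)$ contributes $f(a)/\chi$. Thus $\Xi'(\nu_p)=-\bar f(p)/\chi$ at $\theta=0$, and in general $\Xi'(\pi)-\Xi'(\nu_a)=O(v^2+\theta|v|+\epsilon)$. Altogether,
\[
\Xi=O\big(\varrho_2N+\varrho_3\sqrt N\big)=\theta\,\Err\qquad\text{in the near region.}
\]

\emph{Step 6: choice of constants.} By \eqref{eq:decomp}, $N^2\le C(\bs^2+\kappa^2+v^4+\cD+\cV)$ in the near region. Fix $\delta_0$ small, and require $\Lambda_0$ large and $\theta$ small. For $|\bs|\le\sigma_0$, \eqref{eq:near} and Step 5 then give, in the near region,
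\begin{equation}\label{eq:final}
\Phi_0+\Xi\le-\cD-c\,\theta(\bs^2+\kappa^2+v^4)+C_1\theta(\cD+\cV).
\end{equation}
The constants here do not depend on $M$.

Next fix $\sigma_0$ so small that, for $|\bs|\le\sigma_0$, the right side of \eqref{eq:far} is negative whenever $|v|\ge\delta_0$.

For $\sigma_0\le|\bs|\le\sigma_1$ we take $\beta_0$ constant. If $\bs>0$, take it so large that $\beta\ge2\max S$. If $\bs<0$, take it so small that $|\beta|\bar f\le|\sigma|S$. In both cases \eqref{eq:far} is negative for all $p$.

In all cases not yet covered, compactness gives $\Phi_1\le-c+C_2(\cD+\cV)$. After enlarging $\Lambda_0$ to absorb $\Xi$, we obtain \eqref{eq:final} in these cases too, with new constants.

Finally, choose $M$ so large that the term $-\theta Mc\cV$ from \eqref{eq:pen} cancels $C_1\theta\cV$. Use $C\theta MN\sqrt\cD\le\frac12\cD+C\theta^2M^2N^2$, and take $\theta_0$ small in terms of $M$. The proposition follows.
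\end{proof}

\section{Comparison Principles}

\subsection{Microscopic Principle}
We return to the process on $\Z$. We show that a strict subsolution or supersolution is unlikely to touch the height from below.

Fix $\delta$, $A$ and $\sigma_1$. Let $\theta\le\theta_0$, $H\ge1$ and $T>0$, and suppose that
\begin{equation}\label{eq:cond}
\Lambda\Big(\frac1{\theta T}+H^2\theta^2\Big)\le|\bs|\le\sigma_1,
\end{equation}
where $\Lambda$ is a large constant. Put $\cI=[\tau_0-T,\tau_0]$ if $\bs<0$, and $\cI=[\tau_0-T,\tau_0+T]$ if $\bs>0$. Let $\zeta$ be a $T$-smooth solution of \eqref{eq:HJs} on $\cI$.

Fix $y_0\in\R$ and set $\ell=\sqrt{T/\theta}$. Let $\tz$ be the localisation of $\zeta$ at $(\tau_0,y_0)$ given by Lemma \ref{lem:loc} with $u=1/\theta$. Start the process from a deterministic height at the beginning of $\cI$. Let $h^L$ be the finite system on $(-L,L]$, with the same initial height and the same clocks. We form the weights from $h^L$ and $\tz$.

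\begin{lemma}\label{lem:entropy}
Let $E$ be an event with $\PP(E)>e^{-H}$, on which $h\ge\zeta$ throughout $\cI\times\Z$. There are events $E^L\subset E$ with $\PP(E\setminus E^L)\to0$, on which $h^L=h$ for $|y|\le L/2$, such that the following holds for large $L$. Conditionally on $E^L$, at time $\tau_0$,
\begin{equation}\label{eq:ez}
e+|\bs|z\le C\Big(\frac{\ell}{\theta T}+H\Big).
\end{equation}
The constant $C$ does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Let $E^L$ be the part of $E$ on which, throughout $\cI$, we have $h^L=h$ for $|y|\le L/2$ and $|h^L-h|\le\sqrt L$ for $|y|\le L$. By Lemma \ref{lem:graph}, $\PP(E\setminus E^L)\to0$. By Lemma \ref{lem:loc}, on $E^L$ we have $w_x\le1/2$ and $\sum_xw_x\le C\ell$. Moreover, the weights with $|x|>L/2$ are at most $e^{\theta\sqrt L-cL/\ell}$.

For large $\Lambda$, \eqref{eq:cond} implies the hypotheses of Proposition \ref{prop:local} for $\tz$. By Cauchy--Schwarz,
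\[
\cJ^2\le Cz\sum_x\mu_\tau\big(w_x(\bs^2+(p_x-a_x)^4)\big).
\]
Lemma \ref{lem:evol}, Proposition \ref{prop:local} and \eqref{eq:tel} now give, for $\tau_1<\tau_2$ in $\cI$ and large $L$,
\[
\cJ(\tau_2)-\cJ(\tau_1)\ge\frac{c\theta}{\ell}\int_{\tau_1}^{\tau_2}\cJ^2\,d\tau-H-1.
\]
Let $Z$ denote the right side of \eqref{eq:ez}. Lemma \ref{lem:ric}, applied before $\tau_0$, gives $\cJ(\tau_0)\ge-Z$. If $\bs<0$, then $\beta\le-c|\bs|$, and this is the claim.

If $\bs>0$, Lemma \ref{lem:ric} applied after $\tau_0$ also gives $\cJ(\tau_0)\le Z$. Both bounds hold for $b=1.8$ and for $b=2.5$. The two corresponding values of $\cJ$ differ by at least $c\bs z$. This bounds $\bs z$, and then $e$.
\end{proof}

\begin{proposition}\label{prop:touch}
If $\Lambda$ is large enough, the following event has probability at most $e^{-H}$:
\[
h\ge\zeta\text{ on }\cI\times\Z,\quad\text{and}\quad h(\tau_0,y)\le\zeta(\tau_0,y)+22/\theta\ \text{ for some }y\text{ with }|y-y_0|\le\ell.
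\]
\end{proposition}

\begin{proof}
Suppose not, and apply Lemma \ref{lem:entropy} to this event. On $E^L$ we have $\max_xw_x\ge c$ at time $\tau_0$.

On the other hand, $w_{x+1}=w_xe^{-\theta(\eta_x-a_x)}$. Given $\cF_{x-1}$, the increment $w_{x+1}-w_x$ has mean $O(w_x(\theta|p_x-a_x|+\theta^2))$ and variance $O(\theta^2w_x)$. Doob's inequality and Cauchy--Schwarz give
\[
\mu_{\tau_0}\big(\max_xw_x\big)\le C\big(\theta\sqrt z+\theta\sqrt{ez}+\theta^2z\big)+o(1)\qquad\text{as }L\to\infty.
\]
By \eqref{eq:ez} and \eqref{eq:cond},
\[
\theta\sqrt{ez}\le C\big((\theta T|\bs|)^{-1/2}+H\theta|\bs|^{-1/2}\big)\le C\Lambda^{-1/2}.
\]
In the same way, $\theta^2z\le C/\Lambda$. For large $\Lambda$ this is a contradiction.
\end{proof}

By the Markov property, Proposition \ref{prop:touch} also holds when the height at the beginning of $\cI$ is random.

\subsection{Comparison on the KPZ Scale}
The next result takes the place of the microscopic comparison principle of \cite{Y}. Write
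\[
m_\zeta(\tau)=\inf_{y\in\Z}\big(h(\tau,y)-\zeta(\tau,y)\big),\qquad\sE(T,u)=\min\big(u^{3/2}T^{-1/2},\,u\big).
\]

\begin{proposition}\label{prop:comp}
There are $C_0,c_0>0$ with the following property. Let $T,u>0$, let $\zeta$ be a $T$-smooth solution of \eqref{eq:HJ} on $[0,T]$, and let $y_\tau$ be one of its characteristics. For any initial height with $m_\zeta(0)$ finite, each of the following fails with probability at most $C_0e^{-c_0\sE(T,u)}$.
\begin{enumerate}
\item[(a)] $h(\tau,y)\ge\zeta(\tau,y)+m_\zeta(0)-u$ for all $\tau\le T$ and $|y-y_\tau|\le\sqrt{uT}$.
\item[(b)] $m_\zeta(T)\le m_\zeta(0)+u$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $u\ge VT$, Lemma \ref{lem:graph} bounds both probabilities by $2e^{-u/2}$, for any slopes in $[0,1]$. For $u<VT$ we argue by downward induction on $u/T$. Each step uses only pairs for which this ratio is at least doubled or is at least $V$.

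To close the induction we prove slightly more: the slopes may lie within $\iota\sqrt{u/T}$ of $[\delta,1-\delta]$. Here $\iota$ is the small constant of Lemma \ref{lem:loc}, chosen with $4\iota\sqrt V\le\delta$. All slopes below then lie in $[\delta/2,1-\delta/2]$.

We fix the constants in this order. First $\Lambda$ comes from Proposition \ref{prop:touch} with $\sigma_1=20V$. Then we take an integer $n\ge6\Lambda$, a large integer $K$, a small $c_0$, and a large $C_0$. Write $\sE=\sE(T,u)$ and $\ell=\sqrt{uT}$. We may assume that $m_\zeta(0)=0$ and $e^{-c_0\sE}\le1/C_0$. In particular, $\sE$, $u$ and $T$ are as large as we wish.

For (b), choose $y_0$ so that $h(0,y_0)\le\zeta(0,y_0)+1$. In both cases let $\tz$ be the localisation of $\zeta$ at $(0,y_0)$ with parameter $u$, and put $m=m_{\tz}$. Then $m\ge m_\zeta$, and in case (b) we have $m(0)\le1$.

\emph{Distant sites.} Take the characteristics of $\zeta$ that start at $y_0+i\ell/C$, for $i\in\Z$. Their $\ell$-neighbourhoods cover the strip. For large $|i|$, apply (a) with the pair $(T,|i|^{1/2}u)$ along the $i$th one. There we have $\zeta-\tz\ge c|i|u$, and $\sE(T,|i|^{1/2}u)\ge|i|^{1/2}\sE$. So there is a constant $R$ such that, outside an event of probability $CC_0e^{-2c_0\sE}$,
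\begin{equation}\label{eq:distant}
h(\tau,y)\ge\tz(\tau,y)+u\qquad\text{whenever }|y-y_\tau|\ge R\ell.
\end{equation}

\emph{Short times.} Put
\[
\Delta=T/K,\qquad\tau_k=k\Delta,\qquad1/\theta=\min(K^{-1/6}u,\,V\Delta).
\]
Then $1/\theta\ge u/K$. For large $K$, the function $\tz$ is admissible for the pair $(\Delta,1/\theta)$. If $1/\theta<V\Delta$, then $\sE(\Delta,1/\theta)\ge K^{1/4}V^{-1/2}\sE\ge2\sE$. Otherwise the base case gives the bound $2e^{-\sE/(2K)}$.

Starting from each time $\tau_k$, apply (b), and apply (a) along $C_K$ characteristics that cover the region $|y-y_\tau|\le R\ell$. Together with \eqref{eq:distant}, this shows that outside an event of probability $C_KC_0e^{-2c_0\sE}$,
\begin{equation}\label{eq:short}
m(\tau_{k+1})\le m(\tau_k)+1/\theta,\qquad m(\tau)\ge\min\big(m(\tau_k)-1/\theta,\,u\big)\quad\text{for }\tau\in[\tau_k,\tau_{k+1}].
\end{equation}
We assume \eqref{eq:distant} and \eqref{eq:short} from now on.

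\emph{The barrier.} On $[\tau_n,\tau_{K-n}]$, define $\Sigma$ by
\[
\Sigma(\tau_n)=0,\qquad\Sigma'(\tau)=\frac{10n}\theta\Big(\frac1\tau+\frac1{T-\tau}\Big).
\]
Then $\Sigma'\le20/(\theta\Delta)\le\sigma_1$. For large $K$, both $\Sigma$ and $10n/\theta$ are at most $u/10$.

Let $T_k=\min(\tau_k,T-\tau_k)/20$. Within distance $T_k$ of $\tau_k$, the function $\Sigma'$ varies by a factor less than $1.2$ and is at least $2\Lambda/(\theta T_k)$. So Proposition \ref{prop:touch} applies at time $\tau_k$ to $\tz\pm\Sigma+\text{const}$, with time scale $T_k$ and
\[
H=(\theta^3T)^{-1/2}\ge K^{-3/2}\sE\ge2c_0\sE.
\]

\emph{Proof of (a).} Suppose that $m(\tau_k)<-4n/\theta-\Sigma(\tau_k)$ for some $k\in[n,K-n]$, and take the least such $k$. By \eqref{eq:short} we have $k>4n$, and
\[
h\ge\tz-\Sigma-(4n+1)/\theta\qquad\text{on }[\tau_n,\tau_k]\times\Z.
\]
At time $\tau_k$ the two sides come within $1/\theta$ of each other. By \eqref{eq:distant}, they do so at a site within $R\ell$ of $y_{\tau_k}$. Apply Proposition \ref{prop:touch} with $\bs<0$, and take a union bound over $k$ and over $C_K$ spatial intervals. This shows that the supposition has probability at most $C_Ke^{-H}$.

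Otherwise, \eqref{eq:short} gives $m\ge-u/2$ on $[0,T]$. Since $\zeta-\tz\le u/2$ within distance $\ell$ of $y_\tau$, (a) holds.

\emph{Proof of (b).} Suppose that $m(T)>u$. Let $k$ minimise $m(\tau_k)-\Sigma(\tau_k)$ over $[n,K-n]$. The minimum is at most $m(\tau_n)\le1+n/\theta$.

Between indices $n$ and $4n$, the barrier gains more than $1/\theta$ per step, so $k\ge4n$ by \eqref{eq:short}. At indices beyond $K-4n$ we have $m-\Sigma\ge u-4n/\theta-u/10$, which exceeds the minimum. So $k\le K-4n$.

Round the minimum down to a multiple $\bar m$ of $1/\theta$. There are at most $C_K$ possible values of $\bar m$. By \eqref{eq:short},
\[
h\ge\tz+\Sigma+\bar m-21/\theta\qquad\text{on }[\tau_n,\tau_{K-n}]\times\Z.
\]
At time $\tau_k$ the two sides come within $22/\theta$ of each other, at a site within $R\ell$ of $y_{\tau_k}$. Proposition \ref{prop:touch} with $\bs>0$ bounds the probability of this by $C_Ke^{-H}$. Otherwise, $m_\zeta(T)\le m(T)\le u$.

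In both cases the total probability of failure is at most $C_KC_0e^{-2c_0\sE}\le C_Ke^{-c_0\sE}$. Taking $C_0\ge C_K$ closes the induction.
\end{proof}

Apply (a) with the pair $(T,(1+|i|)^{1/2}u)$ along the $i$th characteristic of the covering used above. Outside an event of probability $Ce^{-c_0\sE(T,u)}$, this gives
\begin{equation}\label{eq:global}
h(\tau,y)\ge\zeta(\tau,y)+m_\zeta(0)-Cu\Big(1+\frac{|y-y_\tau|}{\sqrt{uT}}\Big)^{1/2}\qquad\text{for all }\tau\le T,\ y\in\Z.
\end{equation}

\section{Proofs of Theorem \ref{thm:main}, Theorem \ref{thm:ent} and Theorem \ref{thm:all}}

Fix $(t,x)$, and let $u=st^{1/3}$ with $1\le s\le t^{2/3}$. We use classical solutions that focus at $(t,x)$. For $0<d<1/2$, let $b_d(q)=-\log((q-d)(1-d-q))$, which is positive, and define
\[
\zeta_d(\tau,y)=\min_{d<q<1-d}\big[q(y-x)+(t-\tau)f(q)+b_d(q)\big],\qquad m_d=m_{\zeta_d}.
\]
This function solves \eqref{eq:HJ}, and its slope is the minimiser $q$. We have
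\[
\partial_yq=-\big((t-\tau)f''+b_d''\big)^{-1},\qquad|b_d'''|\le C(b_d'')^{3/2}.
\]
Hence $\zeta_d$ is $T$-smooth on $\{t-\tau\ge T\}$ for $T\ge1/2$, with constants depending on $d$.

\begin{lemma}\label{lem:dyadic}
Suppose that $h(0,\cdot)-\zeta_d(0,\cdot)$ grows at least linearly at $\pm\infty$. Then
\[
\PP\big(m_d(t)>m_d(0)+Cu\big)\le Ce^{-cs^{3/2}}.
\]
If the initial configuration is empty to the left of $x-Vt$ and full to the right of $x+Vt$, then also
\[
\PP\big(m_d(t)<m_d(0)-Cu\big)\le Ct\,e^{-cs^{3/2}}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:graph}, $m_d$ is almost surely finite at each time. Let $t_k=(1-2^{-k})t$. As long as $2^{-k}t>u$, apply Proposition \ref{prop:comp}(b) on $[t_k,t_{k+1}]$ with parameter $2^{-k/6}u$. The corresponding value of $\sE$ is at least $c2^{k/4}s^{3/2}$. So both the errors and the probabilities are summable in $k$. The remaining time is at most $u$, and $u\ge s^{3/2}$, so Lemma \ref{lem:graph} handles it.

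For the second claim, note that empty and full windows admit no moves. Outside an event of probability $2e^{-t}$, nothing happens beyond distance $2Vt$ from $x$. Thus $h-\zeta_d\ge m_d(0)$ beyond distance $Ct$ at all times. On the other sites, use Proposition \ref{prop:comp}(a) on the same time intervals, with a union bound over at most $Ct$ characteristics.
\end{proof}

Let $\mathsf c_d(y)=\min\{d(y-x),\,(1-d)(y-x)\}$. Then $\mathsf c_{d'}-\mathsf c_d=(d'-d)|y-x|$.

\begin{lemma}\label{lem:cone}
Suppose that $h(t,\cdot)\ge Z+\mathsf c_{7\delta/8}$ and $m_{\delta/2}(t)\le Z'$. Then
\[
Z\le h(t,x)\le Z'+6(Z'-Z)+C.
\]
\end{lemma}

\begin{proof}
We have $\zeta_{\delta/2}(t,\cdot)\le\mathsf c_{3\delta/4}+C$. So some $y$ satisfies $h(t,y)\le Z'+\mathsf c_{3\delta/4}(y)+C$. The first hypothesis then gives $\frac\delta8|y-x|\le Z'-Z+C$. The increments of $h$ lie in $\{0,1\}$, so
\[
h(t,x)\le h(t,y)-\mathsf c_0(y)\le Z'+\tfrac34\delta|y-x|+C.\qedhere
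\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Empty the initial configuration to the left of $x-Vt$ and fill it to the right of $x+Vt$. By Lemma \ref{lem:graph}, this changes $h(t,x)$ with probability at most $e^{-t}$.

The infimum defining $m_d(0)$ is now attained within distance $Vt$ of $x$. For $d<\delta$ this gives $\mathfrak h^\delta(t,x)-C\le m_d(0)\le\mathfrak h(t,x)$. Also, $\zeta_d(t,\cdot)\ge\mathsf c_d$.

Apply the second part of Lemma \ref{lem:dyadic} with $d=7\delta/8$, and the first part with $d=\delta/2$. Outside an event of probability $Cte^{-cs^{3/2}}$, Lemma \ref{lem:cone} then applies with $Z=\mathfrak h^\delta(t,x)-Cu$ and $Z'=\mathfrak h(t,x)+Cu$. Rescaling $s$ by a constant gives the theorem.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:main}]
We have $m_\zeta(0)\ge-At^{1/3}$ and $\zeta(t,\cdot)\ge\zeta(t,x)+\mathsf c_\delta$. Since $u\le t$, the error term in \eqref{eq:global} is at most $Cu+\frac\delta8|y-x|$ at time $t$. So the first hypothesis of Lemma \ref{lem:cone} holds with $Z=\zeta(t,x)-Cu$.

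Integrating \eqref{eq:HJ} along the characteristic through $(t,x)$ gives
\begin{equation}\label{eq:foot}
m_{\delta/2}(0)\le h(0,y_0)+\max_{0\le q\le1}\big[q(x-y_0)-tf(q)\big]\le\zeta(t,x)+Ct^{1/3}.
\end{equation}
By Lemma \ref{lem:dyadic}, the second hypothesis holds with $Z'=\zeta(t,x)+Cu$. Both hypotheses hold outside an event of probability $Ce^{-cs^{3/2}}$, which proves the tail bound. Deviations larger than $Ct$ are controlled by Lemma \ref{lem:graph}, so the upper bound on the variance follows.
\end{proof}

The same proof works at any $x'$ with $|x'-x|\le Rt^{2/3}$, with the same $y_0$ and with constants depending on $R$. Indeed, as functions of $x$, the middle term of \eqref{eq:foot} and $\zeta(t,x)$ have the same slope up to $O(1/t)$, and both have second derivatives $O(1/t)$ in this range.

\begin{proof}[Proof of Theorem \ref{thm:ent} and of the lower bound in Theorem \ref{thm:main}]
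Assume that $\varepsilon<1/2$. Let $(x_0,x_1]$ be the window in Theorem \ref{thm:ent}. Fix $s$ so large that the following event $E$ has probability at least $1-\varepsilon/3$: the bound \eqref{eq:global} holds with $T=t$ along the characteristic through $(t,x)$, and $h(t,x_0)\le\zeta(t,x_0)+u$.

Take $M\ge\max(s,R^2)$ and $\theta=1/(Mt^{1/3})$. Let $\hat\zeta$ be the localisation of $\zeta$ at $(t,x)$ with parameter $1/\theta$. On $E$ we have $h\ge\hat\zeta-C/\theta$. Apply Lemma \ref{lem:entropy} to $\hat\zeta-C/\theta+\bs\tau$, with
\[
T=\tau_0=t,\qquad y_0=x,\qquad H=1,\qquad\bs=-2\Lambda/(\theta t).
\]
For large $t$ it gives $e\le CM^{3/2}$, conditionally on $E^L$.

Let $Y$ be the first site $y\ge x_0$ at which $h(t,y)>\zeta(t,y)+2/\theta$. For $x_0<y\le\min(Y,x_1)$ we have $w_y\ge c$ and $|a_y-a|\le CRt^{-1/3}$. Therefore
\[
\sum_{x_0<y\le x_1}\mu_t\big(\mathbf 1_{y\le Y}\,S(p_y|a)\big)\le C(M^{3/2}+R^3)\le CM^{3/2}.
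\]
Sample the configuration from $\mu_t$, and then resample the sites after $Y$ independently from $\nu_a$. Let $\mu'$ be the resulting joint law of $h(t,x_0)$ and the window. Let $\mu''$ be the law with the same $h(t,x_0)$ and an independent window of law $\nu_a$. By the chain rule and convexity, the relative entropy of $\mu'$ with respect to $\mu''$ is at most $CM^{3/2}$.

For large $M$, Hoeffding's maximal inequality gives $\mu''(Y\le x_1)\le e^{-cM^2/R}$. By \eqref{eq:ei},
\[
\mu_t(Y\le x_1)=\mu'(Y\le x_1)\le CRM^{-1/2},
\]
which is at most $\varepsilon/3$ once $M$ is large. Thus, for large $L$, the law $\mu'$ is within $\varepsilon$ of the true law in total variation. This proves Theorem \ref{thm:ent}.

Now take $R=1$ and $\varepsilon=1/4$. Under $\mu''$, the height $h(t,x)$ lies in any given interval of length $\gamma t^{1/3}$ with probability at most $C(\gamma+t^{-1/3})$. By \eqref{eq:ei}, for small $\gamma$ and large $t$, the true probability is at most $1/2$. Hence $\operatorname{Var}h(t,x)\ge\gamma^2t^{2/3}/8$.
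\end{proof}

\appendix
\section{Technical Lemmas}

Let $\varphi(z)=\sqrt{1+z^2}-1$.

\begin{lemma}\label{lem:loc}
Let $\zeta$ be a $T$-smooth solution of $\partial_\tau\zeta+f(\partial_y\zeta)=\sigma(\tau)$ on a time interval of length at most $2T$. Let $y_\tau$ be its characteristic through $(\tau_0,y_0)$. Let $1\le u\le VT$ and $\ell=\sqrt{uT}$.

If $\iota$ is small enough in terms of $\delta$ and $A$, then the same equation has a solution $\tz$ on the same interval with
\[
\tz(\tau_0,y)=\zeta(\tau_0,y)-\iota u\,\varphi\big((y-y_0)/\ell\big).
\]
We call $\tz$ the \emph{localisation} of $\zeta$. Its slopes lie within $\iota\sqrt{u/T}$ of the range of slopes of $\zeta$. It is $T$-smooth with a larger constant $A'$, and
\[
\iota u\,\varphi\Big(\frac{y-y_\tau}{C\ell}\Big)\le(\zeta-\tz)(\tau,y)\le\iota u\,\varphi\Big(\frac{C(y-y_\tau)}{\ell}\Big).
\]
The constants $A'$ and $C$ depend only on $\delta$ and $A$.
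\end{lemma}

\begin{proof}
Let $q=\partial_y\zeta(\tau_0,\cdot)$. The characteristic flow has Jacobian $1+(\tau-\tau_0)f''(q)q'$. This also equals $(1-(\tau-\tau_0)f''(q)\partial_y^2\zeta)^{-1}$, with $\partial_y^2\zeta$ taken at time $\tau$. So the Jacobian is bounded above and below by positive constants.

The perturbation changes $q$, $q'$ and $q''$ by at most $\iota\sqrt{u/T}$, $\iota/T$ and $C\iota T^{-3/2}$ respectively. The Jacobian therefore changes by $O(\iota)$. The method of characteristics then gives $\tz$ and the bounds on its derivatives.

The difference $\zeta-\tz$ is transported by the velocity
\[
\int_0^1f'\big(\vartheta\,\partial_y\zeta+(1-\vartheta)\partial_y\tz\big)\,d\vartheta,
\]
whose Lipschitz constant is $O(1/T)$. The flow of this velocity is uniformly bi-Lipschitz, and it has $y_\tau$ as a trajectory. This gives the last claim.
\end{proof}

\begin{lemma}\label{lem:ric}
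Let $k>0$, and let $\cJ$ be continuous on $[0,T]$. Suppose that
\[
\cJ(\tau_2)-\cJ(\tau_1)\ge k\int_{\tau_1}^{\tau_2}\cJ^2\,d\tau-H\qquad\text{for all }\tau_1<\tau_2.
\]
Then $\cJ(0)\le H+1/(kT)$ and $\cJ(T)\ge-H-1/(kT)$.
\end{lemma}

\begin{proof}
Suppose $\cJ(0)>H$, and put $F(\tau)=\cJ(0)-H+k\int_0^\tau\cJ^2$. Then $\cJ\ge F>0$, so $F'\ge kF^2$. As $F$ is finite on $[0,T]$, this forces $F(0)\le1/(kT)$. For the second claim, apply the first to $-\cJ(T-\cdot)$.
\end{proof}

\begin{lemma}\label{lem:graph}
There is $V>1+\max|f'|$, depending only on the rates, such that the following hold.
\begin{itemize}
\item For $u\ge VT$ and every $y$, outside an event of probability $e^{-u}$,
\[
\sup_{\tau\le T}|h(\tau,y)-h(0,y)|+T\max|f|\le u/2.
\]
\item Let $t\ge1$. Suppose two systems use the same clocks, and that their initial heights and active windows agree within distance $Vt$ of an interval. Then they agree on that interval up to time $t$, outside an event of probability $e^{-t}$.
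\end{itemize}
\end{lemma}

\begin{proof}
Attach to each window a Poisson clock whose rate is the maximal total rate, with independent marks that select the move. The change of $h(\cdot,y)$ is at most $r$ times the number of rings among $r$ windows. The first claim is then a Poisson tail bound.

A discrepancy can travel a distance $Vt$ only along a chain of about $Vt/r$ overlapping windows that ring in order. The expected number of chains of length $k$ from a given window is at most $(Ct)^k/k!$. This gives the second claim.
\end{proof}

\section{Relative Entropy}
The relative entropy of $\mu$ with respect to $\nu$ is $\mathsf H(\mu|\nu)=\mu(\log\frac{d\mu}{d\nu})$. It is jointly convex. By the chain rule, it is the sum of the mean relative entropies of the successive conditional laws. For every event $E$,
\begin{equation}\label{eq:ei}
\mu(E)\le\frac{\log2+\mathsf H(\mu|\nu)}{\log(1+1/\nu(E))};
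\end{equation}
see Appendix 1.8 of \cite{KL}.

\makeatletter
\global\@namedef{r@definition-dummy}{{1.1}{1}}
\AtEndDocument{\immediate\write\@auxout{\string\newlabel{definition-dummy}{{1.1}{1}}}}
\makeatother

\begin{thebibliography}{99}
\bibitem{ACH} A. Aggarwal, I. Corwin, M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.
\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada. Strong hydrodynamic limit for attractive particle systems on $\Z$. \emph{Electron. J. Probab.} 15 (2010).
\bibitem{BKS} M. Bal\'azs, J. Komj\'athy, T. Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48 (2012).
\bibitem{BS} M. Bal\'azs, T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171 (2010).
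\bibitem{CL} M. Crandall, P.-L. Lions. Viscosity solutions of Hamilton--Jacobi equations. \emph{Trans. Amer. Math. Soc.} 277 (1983).
\bibitem{DZ} D. Dauvergne, L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
\bibitem{DOW} C. De Lellis, F. Otto, M. Westdickenberg. Minimal entropy conditions for Burgers equation. \emph{Quart. Appl. Math.} 62 (2004).
\bibitem{FT} J. Fritz, B. T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. \emph{Comm. Math. Phys.} 249 (2004).
\bibitem{GJ} P. Gon\c{c}alves, M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212 (2014).
\bibitem{J} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209 (2000).
\bibitem{KV} M.-J. Kang, A. Vasseur. Criteria on contractions for entropic discontinuities of systems of conservation laws. \emph{Arch. Ration. Mech. Anal.} 222 (2016).
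\bibitem{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56 (1986).
\bibitem{KL} C. Kipnis, C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem{LNS} B. Landon, C. Noack, P. Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. \emph{Ann. Probab.} 51 (2023).
\bibitem{LY} S. Lu, H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156 (1993).
\bibitem{MQR} K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).
\bibitem{QS} J. Quastel, S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem{QV} J. Quastel, B. Valk\'o. Diffusivity of lattice gases. \emph{Arch. Ration. Mech. Anal.} 210 (2013).
\bibitem{R} F. Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140 (1991).
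\bibitem{Y} K. Yang. Stochastic Burgers equation via energy solutions from non-stationary particle systems. arXiv preprint, 2018.
\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22 (1991).
\end{thebibliography}
\end{document}
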